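# Continuity of entropy and unstable pressure along generic families of diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at least three, the topological entropy of a $C^\infty$ diffeomorphism can jump under perturbation. We prove that generic families with any finite number of parameters avoid all such jumps: on any closed manifold, *every* member of a generic $C^\infty$ family is a continuity point of the topological entropy. The same holds for the unstable topological entropy along generic $C^r$ families, $r\ge2$, of partially hyperbolic diffeomorphisms with center of any dimension. Both results extend to pressure. The main step is to show that, after a random perturbation of a family, every ergodic measure of positive entropy of every member persists under $C^1$ perturbations, even if it has zero Lyapunov exponents.

## 1. Introduction

A basic question about entropy and pressure is how they depend on the system. Yomdin [Yo] and Newhouse [Ne] proved that topological entropy is upper semi-continuous on $C^\infty$ diffeomorphisms. Katok [Ka, KM] proved that hyperbolic measures are approximated in entropy by horseshoes, which survive perturbation. Together these results give continuity on surfaces. In higher dimensions a measure of positive entropy may have zero exponents, and continuity fails [Mi]. For instance, a planar horseshoe can disappear at once through a saddle-node in a transverse direction.

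The same problem arises for partially hyperbolic diffeomorphisms. Their unstable entropy was developed by Hu, Hua and Wu [HHW], and their unstable pressure by Hu, Wu and Zhu [HWZ]. Unstable entropy is upper semi-continuous by a theorem of Yang [Ya]. Hua, Saghin and Xia [HSX] proved local constancy results under homological assumptions, and showed that entropy can jump when the center is two-dimensional. Saghin and Yang [SY] proved continuity at time-one maps of Anosov flows and conjectured it for one-dimensional center. The positive results we know of rely on special structure of this kind, or on a hyperbolic measure of large entropy, as in the recent work [BLT, §6.1].

By semi-continuity, a generic single $C^\infty$ map is a continuity point of entropy. This says nothing about families, which cannot avoid bifurcations such as saddle-nodes. The purpose of this paper is to show that jumps of entropy, unlike those bifurcations, have infinite codimension. They occur at no parameter of a generic family (Theorems A and B). To our knowledge this is new even for one-parameter families in dimension three.

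The main ingredient is a substitute for Katok's theorem that allows zero exponents (Theorem C). An unstable disc near a typical orbit has an offset in the neutral directions, and the dynamics does not contract this offset. Positive entropy, however, provides exponentially many detours with almost the same endpoints as a given orbit segment. After a random perturbation, one of the detours cancels most of the offset. Repeating this at finer and finer scales replaces the missing contraction. The probability of failure is so small that all parameters can be treated at once. Steering by a choice of itinerary goes back to the blenders of Bonatti and Díaz [BD] and to the probabilistic argument of Moreira and Yoccoz [MY]. Random perturbations at all scales were used by Tsujii [Ts].

For unstable pressure we also need to express unstable entropy through classical invariants (Theorem D). This part is a transversality argument, in the spirit of the theorem of Ledrappier and Young on random diffeomorphisms [LY88]. It uses Mañé's partition [Ma]. It also uses universal coding to treat all measures simultaneously, an idea found in Bárány, Simon and Śpiewak [BSS]. A related formula for the unstable topological entropy of Anosov maps of tori is due to Humbert [Hu].

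Section 2 contains the statements. Section 3 collects facts on charts and recurrence, and Section 4 constructs the perturbation. Theorems C and D are proved in Sections 5 and 6, and Theorems A and B in Section 7.

## 2. Definitions and statements of results

Let $M$ be a closed Riemannian manifold of dimension $d$. Fix any $p\ge1$ and put $I=[0,1]^p$. A *$C^r$ family* $(f_a)_{a\in I}$ is a $C^r$ map $I\times M\to M$ such that each $f_a$ is a diffeomorphism. These families form a Baire space in the $C^r$ topology. For $\varphi\in C(M,\mathbb R)$, let $P(f,\varphi)$ be the topological pressure, and let $\beta(f,\varphi)$ be the maximum of $\int\varphi\,d\mu$ over invariant probability measures.

**Theorem A.** *There is a residual set of $C^\infty$ families such that, for every $a\in I$:*

1. *$h_{\rm top}:\mathrm{Diff}^\infty(M)\to\mathbb R$ is continuous at $f_a$;*
2. *$P:\mathrm{Diff}^\infty(M)\times C(M,\mathbb R)\to\mathbb R$ is continuous at $(f_a,\varphi)$ whenever $P(f_a,\varphi)>\beta(f_a,\varphi)$.*

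**Corollary A.1.** *For a generic $C^\infty$ family, $a\mapsto h_{\rm top}(f_a)$ is continuous on $I$.*

The condition in (2) holds if $\max\varphi-\min\varphi<h_{\rm top}(f_a)$. It cannot be dropped, as one sees from a potential with a tall peak at a disappearing saddle-node fixed point.

A diffeomorphism is *partially hyperbolic* if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We fix the dimensions of the bundles. Let $h^u_\mu(f)$ be the unstable metric entropy, $P^u(f,\varphi)$ the unstable pressure, and $h^u_{\rm top}(f)=P^u(f,0)$. The variational principle [HWZ, Theorem A] states that

$$P^u(f,\varphi)=\sup\Big\{h^u_\mu(f)+\int\varphi\,d\mu:\ \mu\text{ ergodic}\Big\}.\tag{2.1}$$

**Theorem B.** *Let $2\le r\le\infty$. There is a residual set of $C^r$ families of partially hyperbolic diffeomorphisms such that, for every $a\in I$, the following hold in the $C^r$ topology.*

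1. *$h^u_{\rm top}$ is continuous at $f_a$.*
2. *$P^u$ is continuous at $(f_a,\varphi)$ whenever $P^u(f_a,\varphi)>\beta(f_a,\varphi)$.*
3. *If $\dim E^c=1$, the conclusions of Theorem A hold as well.*

Part (3) shows that the conjecture of Saghin and Yang holds along generic families.

**Definition 2.1.** An ergodic measure $\mu$ of $f$ is *persistent* if, for every $\gamma>0$ and every weak\* neighborhood $\mathcal O$ of $\mu$, each $f'$ sufficiently $C^1$-close to $f$ has an ergodic measure $\nu\in\mathcal O$ with $h_\nu(f')>h_\mu(f)-\gamma$.

The next two theorems are prevalence statements in the sense of [HSY].

**Theorem C.** *Let $2\le r<\infty$, and let $\mathcal V$ be a neighborhood of the identity in $\mathrm{Diff}^r(M)$. There is a compactly supported probability measure $\mathbb P$ on $\mathcal V$ with the following property. Given a $C^2$ family $(f_a)$, for $\mathbb P$-almost every $g$ and for every $a\in I$, all ergodic measures of $f_a\circ g$ with positive entropy are persistent.*

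For a partially hyperbolic map, let $\Lambda_\mu$ be the sum of the positive center exponents of an ergodic measure $\mu$, counted with multiplicity. For $C^2$ maps it is known [LY85, HHW] that

$$h^u_\mu\le h_\mu\le h^u_\mu+\Lambda_\mu.\tag{2.2}$$

**Theorem D.** *In the setting of Theorem C, for $\mathbb P$-almost every $g$ and every $a\in I$ such that $F=f_a\circ g$ is partially hyperbolic, each ergodic measure of $F$ satisfies*

$$h^u_\mu(F)=\max\{0,\ h_\mu(F)-\Lambda_\mu\}.$$

## 3. Charts and recurrence

Let $F$ be a $C^2$ diffeomorphism, and let $L\ge e$ be a Lipschitz constant for $F^{\pm1}$. The letter $C$ denotes constants depending only on $M$, on $L$ and on a $C^2$ bound for $F$. From Section 4 on, they may also depend on $r$ and on the family.

### 3.1. Frames and graphs

We split $\mathbb R^d$ into coordinate blocks and use the maximum of the Euclidean norms of the blocks. The closed ball of radius $R$ about $0$ is $B(R)$.

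A *frame* is a pair $\xi=(x,\Theta)$, where $\Theta:\mathbb R^d\to T_xM$ is a linear isomorphism with $\|\Theta\|\le1$. Its *distortion* is $\|\Theta^{-1}\|$ and its chart is $\Phi_\xi=\exp_x\circ\,\Theta$. Frames lie in a compact part of the $(d+d^2)$-dimensional manifold $\mathrm{Hom}(\mathbb R^d,TM)$. We fix there a Riemannian distance which dominates the distance between base points.

For a small fixed $\rho_*$, the map $F_{\xi,\xi'}=\Phi_{\xi'}^{-1}F\Phi_\xi$ is defined on $B(\rho_*)$ whenever $d(Fx,x')\le2\rho_*$. The chain rule gives the following estimate.

**(R)** If $\xi,\xi'$ move by at most $\varsigma$ among frames of distortion at most $\ell$, and $F$ moves by at most $\varsigma$ in $C^1$, then $F_{\xi,\xi'}$ moves by at most $C\ell^2\varsigma$ in $C^1$.

**Lemma 3.1** (Oseledets–Pesin reduction; see [KM]). *Let $\mu$ be ergodic with distinct exponents $\lambda_j$, and take one block for each exponent. Given $\epsilon>0$, there are measurable frames $\xi(x)=(x,\Theta_x)$ and a measurable function $\ell\ge1$ such that, almost everywhere:*

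- *$\|\Theta_x^{-1}\|\le\ell(x)$ and $\ell(F^{\pm1}x)\le e^\epsilon\ell(x)$;*
- *$A_x=\Theta_{Fx}^{-1}D_xF\,\Theta_x$ is block diagonal, and its $j$th block has singular values in $[e^{\lambda_j-\epsilon},e^{\lambda_j+\epsilon}]$.*

Since $F$ is $C^2$, it follows that

$$\|DF_{\xi(x),\xi(Fx)}(v)-A_x\|\le C\ell(x)|v|.\tag{3.1}$$

Suppose $G-A$ is $\zeta$-Lipschitz on $B(R)$, with $A$ linear. Composing $G-A$ with the blockwise radial retraction extends $G$ to $\mathbb R^d$ with the same bound. We extend Lipschitz graphs in the same way.

**Lemma 3.2.** *Let $A=\mathrm{diag}(A_1,A_2)$ on $V_1\times V_2=\mathbb R^d$, with $\|A_1^{-1}\|\le e^{-\nu}$, $\|A_2\|\le e^{\nu'}$ and $\nu>\max\{0,\nu'\}$. Let $G-A$ be $\zeta$-Lipschitz, with $\zeta$ small in terms of $\nu,\nu'$. Let $u:V_1\to V_2$ be $\vartheta$-Lipschitz, where $\frac12\le\vartheta\le1$.*

*Then $G$ maps the graph of $u$ onto the graph of a $\vartheta$-Lipschitz map $\tilde u$. The induced map of $V_1$ is a homeomorphism which differs from $A_1$ by a $\zeta$-Lipschitz map. With $\Delta_u(v_1,v_2)=v_2-u(v_1)$, we have*

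$$|\Delta_{\tilde u}(Gv)-A_2\Delta_u(v)|\le2\zeta|\Delta_u(v)|.\tag{3.2}$$

*Proof.* The first assertions are the usual graph transform. They follow from $(e^{\nu'}\vartheta+\zeta)/(e^\nu-\zeta)\le\vartheta$. For (3.2), put $\bar v=(v_1,u(v_1))$. Then $Gv-G\bar v$ differs from $(0,A_2\Delta_u(v))$ by at most $\zeta|\Delta_u(v)|$, and $G\bar v$ lies on the graph of the 1-Lipschitz map $\tilde u$. ∎

Now group the blocks as $V^+\times V^0\times V^-$. For $0<\epsilon\le\chi/40$, let $\mathcal A$ be the set of matrices $A=\mathrm{diag}(A^+,A^0,A^-)$ with

$$\|(A^+)^{-1}\|\le e^{-\chi},\qquad\|A^0\|\le e^\epsilon,\qquad\|A^-\|\le e^{-\chi}.$$

The superscript $0-$ denotes the component in $V^0\times V^-$.

A *disc of radius $R$ at $\xi$* is the image under $\Phi_\xi$ of the graph of a 1-Lipschitz map $u:V^+\cap B(R)\to V^0\times V^-$. Its *offset* is $u(0)$. It is an *$(R,\delta)$-disc* if $|u(0)|\le\delta$.

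**Lemma 3.3.** *There is $c_\chi>0$ with the following property. Consider frames $\xi_0,\dots,\xi_n$, matrices $A_k\in\mathcal A$, and radii $R_k\le\rho_*/2$ with $R_{k+1}\le e^{\chi/2}R_k$. Let $F'$ be a $C^1$ diffeomorphism such that $F'_k=F'_{\xi_k,\xi_{k+1}}$ satisfies $\|DF'_k-A_k\|\le\zeta\le c_\chi$ on $B(2R_k)$. Put $e_k=F'_k(0)$.*

*For each disc $D$ of radius $R_0$ at $\xi_0$, with offset $o_0$, there are vectors $o_k$ satisfying*

$$|o_{k+1}-A_k^{0-}o_k-e_k^{0-}|\le2\zeta|o_k|+|e_k^+|\tag{3.3}$$

*for which the following holds. If $|o_k|,|e_k|\le c_\chi R_k$ for all $k$, then $D$ has a compact subset whose $k$th iterate lies in $\Phi_{\xi_k}(B(2R_k))$ and whose $n$th iterate is a disc of radius $R_n$ at $\xi_n$ with offset $o_n$.*

*Proof.* Extend the maps and the initial graph. Let $u_k$ be the successive graphs, and put $o_k=u_k(0)$. Then (3.3) follows from (3.2) at $v=0$.

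The induced map $\phi_k$ of $V^+$ expands by at least $e^{2\chi/3}$, and $|\phi_k(0)|\le2c_\chi R_k$. Hence $\phi_k^{-1}(B(R_{k+1}))\subset B(R_k)$ if $c_\chi$ is small. Over $B(R_k)$ the graph of $u_k$ lies in $B(2R_k)$, where the extended map is the true one. ∎

### 3.2. Recurrence

Let $B_n(x,\varepsilon)$ be the Bowen ball. The Brin–Katok theorem [BK] states that, for ergodic $\mu$ and almost every $x$, the upper and lower limits of $-\frac1n\log\mu(B_n(x,\varepsilon))$ increase to $h_\mu(F)$ as $\varepsilon\to0$. The next lemma is a variant of a standard return time estimate [OW].

**Lemma 3.4.** *If $\mu$ is ergodic and $h=h_\mu(F)>0$, then for almost every $x$,*

$$\frac1n\log\min_{-n\le i<j\le n}d(F^ix,F^jx)\longrightarrow0.$$

*Proof.* Fix $0<\gamma<1$ and a much smaller $\gamma'>0$. There are $\varepsilon>0$ and a set $Y$ of measure greater than $1-\gamma'$ on which, for all large $k$,

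$$\mu(B_k(x,\varepsilon/2))\ge e^{-k(h+\gamma')},\qquad\mu(B_k(x,2\varepsilon))\le e^{-k(h-\gamma')}.$$

Put $Y_k=\{x\in Y:d(F^kx,x)\le e^{-\gamma k}\}$ and $l=\lfloor\gamma k/(2\log L)\rfloor$. For $x\in Y_k$, the orbit during $[k,k+l]$ repeats the orbit during $[0,l]$ up to $e^{-\gamma k/2}$. So the $(k+l,2\varepsilon)$-balls about a maximal $(k,\varepsilon)$-separated subset of $Y_k$ cover $Y_k$. Therefore

$$\mu(Y_k)\le e^{k(h+\gamma')-(k+l)(h-\gamma')},$$

which is summable.

Almost no point is periodic. Hence there are $c>0$ and a set $Z$ of positive measure on which $d(F^kx,x)\ge ce^{-\gamma k}$ for all $k\ge1$. By the ergodic theorem, every $i\in[-n,n]$ is within $o(n)$ of a visit of a typical orbit to $Z$. This gives $d(F^ix,F^jx)\ge cL^{-o(n)}e^{-2\gamma n}$, and $\gamma$ is arbitrary. ∎

## 4. Random perturbations

### 4.1. The measure $\mathbb P$

For integers $s\ge1$, put $\rho_s=e^{-s}$ and $\alpha_s=\rho_s^{r+1}$. Let $\mathcal N_s$ be a maximal $\rho_s$-separated subset of $M$, so that $\#\mathcal N_s\le C\rho_s^{-d}$. We regard these sets as disjoint for different $s$.

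Fix a smooth function on $\mathbb R^d$ equal to $1$ on the Euclidean ball of radius $2$ and supported in the open ball of radius $3$, and call it $\psi_0$. For $b\in\mathcal N_s$ and $t\in\mathbb R^d$, let $X_{b,t}$ be the vector field given by $\psi_0(v/\rho_s)\,t$ in normal coordinates at $b$.

For $s\ge s_*$ and $b\in\mathcal N_s$, choose independent vectors $\omega_b$, each uniformly distributed in the Euclidean ball of radius $\alpha_s$. Set

$$X_\omega=\sum_bX_{b,\omega_b},\qquad g_\omega(z)=\exp_zX_\omega(z).$$

The supports at each scale have bounded overlap, so $\|X_\omega\|_{C^r}\le C\sum_{s\ge s_*}\rho_s$. For large $s_*$, the map $\omega\mapsto g_\omega$ is therefore continuous from a compact space into $\mathcal V$. Let $\mathbb P$ be the law of $g_\omega$.

Fix a $C^2$ family $(f_a)$. The maps $F=f_a\circ g_\omega$ have uniform $C^2$ bounds and a common constant $L$. They depend on $a$ in a Lipschitz way in $C^1$. For $b\in\mathcal N_s$, the construction gives two further properties.

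**(P1)** Changing $\omega_b$ from $t$ to $t'$ changes $F$ only on $B(b,3\rho_s)$, and by at most $C|t-t'|/\rho_s$ in $C^1$.

**(P2)** If $d(z,b)\le2\rho_s$, then $\omega_b\mapsto F(z)$ is a bi-Lipschitz embedding, with uniform constant.

Given $\kappa\in(0,1)$, fix a partition $\mathfrak B_s$ of $\mathcal N_s$ into at most $Ce^{d\kappa s}$ classes, each $10\rho_s$-separated and of diameter at most $e^{-\kappa s}$.

### 4.2. Chains

A *type* consists of a block decomposition grouped as $V^+\times V^0\times V^-$, positive rationals $\chi,\epsilon,\kappa$, and an integer $N$, subject to

$$\kappa\le\tfrac1{100},\qquad N\chi\ge1,\qquad\epsilon\le\min\{\chi/40,\ c_\chi,\ \kappa/(20N)\}.$$

There are countably many types. Fix one, and put

$$K=r+d+3,\quad n=Ns,\quad\delta_s=e^{-Ks},\quad\theta_s=e^{-3\kappa s}\delta_s,\quad J_s=\lceil e^{9d\kappa s}\rceil.$$

Let $\mathcal X_s$ be a $\delta_s^2$-dense subset of the frames of distortion at most $e^{\kappa s}$, with $\#\mathcal X_s\le C\delta_s^{-2(d+d^2)}$.

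**Definition 4.1.** A *$q$-chain* for $F$ from $\xi_0$ to $\xi_n$ consists of frames $\xi_k=(x_k,\Theta_k)$ of distortion at most $e^{\kappa s}$ and matrices $A_k\in\mathcal A$. We require that $d(Fx_k,x_{k+1})\le\rho_*$ and that $F_k=F_{\xi_k,\xi_{k+1}}$ satisfy

$$\|DF_k-A_k\|\le qe^{-s/2}\quad\text{on }B(2\rho_s),\qquad0\le k<n.$$

The vectors $e_k=F_k(0)$ are its *jumps*.

- The chain is *straight through $b\in\mathcal N_s$* if all $|e_k|\le q\theta_s$ and there is $k_*<n$ such that $d(x_{k_*},b)\le2\rho_s$, while $d(x_k,b)\ge3e^{-\kappa s}$ for all other $k<n$.
- For $c\in V^0$ with $|c|\le\delta_s$, the chain is *$c$-correcting* if there is $k_*<n$ such that $|e_k-\bar e_k|\le q\theta_s$ for all $k$. Here $\bar e_k=0$ for $k\ne k_*$, and
$$\bar e_{k_*}=(0,\,-A^0_{k_*}\cdots A^0_0c,\,0).$$

By compactness, the existence of either kind of chain is a closed condition on $\omega$. By (R), for large $s$, moving $F$ by $C\delta_s^2$ in $C^1$ raises $q$ by at most one. For a correcting chain, we may at the same time move $c$ and the two end frames by $\delta_s^2$.

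**Lemma 4.2.** *Let $s$ be large, and let $D$ be a $(\rho_s,\delta_s)$-disc at $\xi$ whose offset has $V^0$-component $c$. If $F'$ has a $c$-correcting 5-chain from $\xi$ to $\xi'$, then $F'^n(D)$ contains a $(\rho_s,e^{-\kappa s}\delta_s)$-disc at $\xi'$.*

*Proof.* Use Lemma 3.3 with $R_k=\rho_s$. Define $\bar o_0=o_0$ and $\bar o_{k+1}=A_k^{0-}\bar o_k+\bar e_k^{0-}$. Then $|\bar o_k|\le e^{\epsilon n}\delta_s$. The $V^0$-component of $\bar o_n$ vanishes, so $|\bar o_n|\le e^{-\chi n}\delta_s\le e^{-s}\delta_s$. By (3.3),

$$|o_{k+1}-\bar o_{k+1}|\le e^{2\epsilon}|o_k-\bar o_k|+10\big(e^{-s/2}e^{\epsilon n}\delta_s+\theta_s\big).$$

Since $\epsilon n\le\kappa s/20$, this gives $|o_k-\bar o_k|\le e^{-2\kappa s}\delta_s$ for all $k\le n$. All offsets and jumps are thus smaller than $c_\chi\rho_s$, and $|o_n|\le e^{-\kappa s}\delta_s$. ∎

### 4.3. Many straight chains force a correcting chain

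**Proposition 4.3.** *Almost surely, for every type and all large $s$, the following holds for all $a\in I$, $\xi,\xi'\in\mathcal X_s$ and $\mathcal B\in\mathfrak B_s$. Suppose that $f_a\circ g_\omega$ has straight 1-chains from $\xi$ to $\xi'$ through at least $J_s$ points of $\mathcal B$. Then, for every $|c|\le\delta_s$, it has a $c$-correcting 4-chain from $\xi$ to $\xi'$.*

*Proof.* Fix the type and $s,a,\xi,\xi',\mathcal B,c$. All chains below go from $\xi$ to $\xi'$. Consider the event that there are straight 2-chains through $J_s$ points of $\mathcal B$, but no $c$-correcting 3-chain. We claim that its probability is at most $\exp(-e^{\kappa s})$.

Condition on all coordinates of $\omega$ outside $\mathcal B$. A chain that is straight through $b\in\mathcal B$ involves $F$ only within distance $2\rho_s$ of the points $x_k$, $k<n$. By (P1), no coordinate $\omega_{b'}$ with $b'\in\mathcal B\setminus\{b\}$ affects $F$ there, and $\omega_b$ affects only $F_{k_*}$. The existence of a straight 2-chain through $b$ is therefore an event $\{\omega_b\in T_b\}$, where $T_b$ does not depend on the other coordinates in $\mathcal B$.

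Write $|T|$ for normalized Lebesgue measure on the range of $\omega_b$. Put

$$\Delta=e^{\kappa s}\delta_s,\qquad T_b^\circ=\{t\in T_b:|t|\le\alpha_s-\Delta\}.$$

The choice of $K$ gives

$$\sum_{b\in\mathcal B}|T_b\setminus T_b^\circ|\le C\rho_s^{-d}\Delta/\alpha_s\le1.\tag{4.1}$$

Take $t_0\in T_b^\circ$ and a corresponding chain. The point $\Phi_{\xi_{k_*+1}}(\bar e_{k_*})$ is within $C(e^{\epsilon n}\delta_s+\theta_s)$ of $F(x_{k_*})$. By (P2), there is $t_1$ with $|t_1-t_0|\le\Delta/2$ such that, for $\omega_b=t_1$, the jump at time $k_*$ is exactly $\bar e_{k_*}$.

If $|\omega_b-t_1|\le e^{-5\kappa s}\delta_s$, that jump differs from $\bar e_{k_*}$ by at most $Ce^{-4\kappa s}\delta_s\le\theta_s$. By (P1) and (R), the derivative of $F_{k_*}$ has changed by at most $Ce^{2\kappa s}\Delta/\rho_s\le e^{-s/2}$. So the same frames and matrices form a $c$-correcting 3-chain, whatever the other coordinates in $\mathcal B$ are.

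Do this for each $t_0$ in a maximal $2\Delta$-separated subset of $T_b^\circ$. The resulting small balls are disjoint, while the balls of radius $2\Delta$ about the points $t_0$ cover $T_b^\circ$. The union $S_b$ of the small balls therefore satisfies

$$|S_b|\ge e^{-7d\kappa s}|T_b^\circ|,\tag{4.2}$$

and $\omega_b\in S_b$ guarantees a $c$-correcting 3-chain.

Put $\mathsf m=\sum_{b\in\mathcal B}|T_b|$. There are two cases.

- If $\mathsf m\le J_s/10$, independence shows that $J_s$ of the events $\{\omega_b\in T_b\}$ occur with probability at most $\mathsf m^{J_s}/J_s!\le e^{-J_s}$.
- If $\mathsf m>J_s/10$, then (4.1) and (4.2) give $\sum_b|S_b|\ge e^{\kappa s}$. The probability that no event $\{\omega_b\in S_b\}$ occurs is then at most $\exp(-e^{\kappa s})$.

This proves the claim.

Now let $a$ and $c$ range over $\delta_s^2$-dense finite sets. The number of choices of $(a,c,\xi,\xi',\mathcal B)$ is at most exponential in $s$. By the Borel–Cantelli lemma, almost surely none of the above events occurs for large $s$. Passing from an arbitrary $(a,c)$ to a nearby pair in these finite sets raises $q$ by one, and so does passing back. Finally, intersect over all types. ∎

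## 5. Persistence of measures of positive entropy

*Proof of Theorem C.* Let $\omega$ satisfy Proposition 4.3, and let $F=f_a\circ g_\omega$. Let $\mu$ be ergodic with $h=h_\mu(F)>0$. Fix $0<\gamma<\min\{h/2,1/2\}$ and finitely many continuous test functions bounded by $1$.

**Step 1. Constants.** Group the Oseledets blocks as $V^+\times V^0\times V^-$ according to the sign of the exponent. Take a rational $\chi>0$ smaller than half the modulus of every nonzero exponent. Choose $\kappa$, then $N$, then $\epsilon$, forming a type and satisfying

$$11d\kappa\le\frac h{12\log L},\qquad Nh>16K(d+d^2),\qquad8C_2\epsilon\le\gamma,\quad\text{where }C_2=\frac{6NK}\kappa.$$

Use the frames of Lemma 3.1 for this $\epsilon$. Then $A_x\in\mathcal A$.

Choose $\varepsilon_1>0$ so small that the test functions vary by at most $\gamma$ at distance $\varepsilon_1$. By the Brin–Katok theorem, Lemma 3.4 and the ergodic theorem, we may also arrange that there is a set $X_0$ of positive measure on which $\ell\le\ell_0$ and, uniformly for all large $n$:

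- (i) $\mu(B_n(x,2\varepsilon_1))\le e^{-n(h-\gamma)}$;
- (ii) $d(F^ix,F^jx)\ge e^{-\kappa n/(2N)}$ for $0\le i<j\le n$;
- (iii) the averages of the test functions up to time $n$ are within $\gamma$ of their integrals.

We write

$$(x,R,\delta)\xrightarrow{\ n\ }(x',R',\delta')$$

if, for all $F'$ in some $C^1$ neighborhood of $F$, the $F'^n$-image of every $(R,\delta)$-disc at $\xi(x)$ contains an $(R',\delta')$-disc at $\xi(x')$. Such arrows can be composed.

**Step 2. One correction.** We claim that there is a set $X\subset X_0$ of positive measure such that, for all $x\in X$ and all sufficiently large $s$, uniformly in $x$,

$$(x,\rho_s,\delta_s)\xrightarrow{\ Ns\ }(F^{Ns}x,\rho_s,e^{-\kappa s}\delta_s).\tag{5.1}$$

Put $n=Ns$. For $x\in X_0$ and $k\le n$, we have $\ell(F^kx)\le\ell_0e^{\epsilon n}\le e^{\kappa s}$. Partition $X_0$ according to the points $\xi,\xi'\in\mathcal X_s$ nearest to $\xi(x)$ and $\xi(F^nx)$. By the choice of $N$, the classes of measure less than $e^{-nh/4}$ have total measure summable in $s$. So there is $X\subset X_0$ of positive measure such that, for all large $s$, the class $Y$ of each $x\in X$ has $\mu(Y)\ge e^{-nh/4}$.

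Let $b(z)$ be a nearest point of $\mathcal N_s$ to $z$, and put $l=\lfloor s/(2\log L)\rfloor$. There are at most $3N\log L$ multiples of $l$ in $[0,n)$. Two points of $Y$ with the same values of $b(F^k\,\cdot)$ at these times stay within $2e^{-s/2}$ of each other up to time $n$. By (i), each such group of points has measure at most $e^{-nh/2}$. So there are at least $e^{nh/4}$ groups, and for some $k_*<n$,

$$\#\,b(F^{k_*}Y)\ge e^{sh/(12\log L)}.$$

By the choice of $\kappa$, at least $J_s$ of these net points belong to a single $\mathcal B\in\mathfrak B_s$.

For $y\in Y$, take the frames $\xi(F^ky)$ and replace the first and last by $\xi$ and $\xi'$. By (3.1), (R) and (ii), they form a straight 1-chain through $b(F^{k_*}y)$. Proposition 4.3 now gives $c$-correcting 4-chains from $\xi$ to $\xi'$ for all $|c|\le\delta_s$. These are 5-chains from $\xi(x)$ to $\xi(F^nx)$ for every $F'$ within $\delta_s^2$ of $F$ in $C^1$. Lemma 4.2 yields (5.1).

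**Step 3. Following an orbit.** Put $R(x)=c_1/\ell(x)$. Here $c_1\le\min\{\varepsilon_1/8,\rho_*/2\}$ is so small that the right side of (3.1) is at most $\epsilon/2$ on $B(2R(x))$. Suppose that $R_0\le R(x)$ and $e^{4\epsilon m}\delta\le c_\chi R_0$. Then

$$(x,R_0,\delta)\xrightarrow{\ m\ }\big(F^mx,\ \min\{e^{\chi m/2}R_0,R(F^mx)\},\ e^{3\epsilon m}\delta\big),\tag{5.2}$$

and the orbits involved stay within $\varepsilon_1/4$ of the orbit of $x$.

To see this, apply Lemma 3.3 with $\zeta=\epsilon$ and $R_k=\min\{e^{\chi k/2}R_0,R(F^kx)\}$, noting that $R_k\ge e^{-\epsilon k}R_0$. The jumps tend to zero as $F'\to F$, and $e^\epsilon+2\epsilon<e^{3\epsilon}$. So (3.3) gives $|o_k|\le e^{3\epsilon k}\delta$ when $F'$ is close enough to $F$.

**Step 4. Corrections at all scales.** By the ergodic theorem, there are $X'\subset X$ of positive measure and a large $s_0$ with the following property. For $x\in X'$ and $s\ge s_0$, every interval of length $Ns$ in $[0,(C_2+2N)s]$ contains a visit of $x$ to $X$.

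Put $s_{j+1}=\lfloor(1+\frac\kappa{2K})s_j\rfloor$, so that $s_{j+1}\ge(1+\frac\kappa{3K})s_j$. For $x\in X'$, let $m_0=0$, and let $m_{j+1}$ be the first visit to $X$ at or after time $m_j+Ns_j$. By induction,

$$m_{j+1}\le m_j+2Ns_j,\qquad m_j\le C_2s_j.$$

At time $m_j$, apply (5.1) at scale $s_j$. Then use (5.2) to wait until time $m_{j+1}$. The wait multiplies the bound on the offset by at most $e^{3\epsilon Ns_j}\le e^{\kappa s_j/2}$, and $e^{-\kappa s_j/2}\delta_{s_j}\le\delta_{s_{j+1}}$. Therefore, for all $x\in X'$ and all $j$,

$$(x,\rho_{s_0},\delta_{s_0})\xrightarrow{\ m_j\ }(F^{m_j}x,\rho_{s_j},\delta_{s_j}).\tag{5.3}$$

**Step 5. Closing up.** Choose $X''\subset X'$ of positive measure on which the frames $\xi(x)$ vary by at most a small number $\varsigma$. By the ergodic theorem, there are arbitrarily large $T$ for which $Z_T=X''\cap F^{-T}X''$ has measure at least $\mu(X'')^2/2$.

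Let $j$ be the least index with $s_j\ge4\epsilon T$. Then $s_j\le8\epsilon T$ and $m_j\le\gamma T$. For $x\in Z_T$, apply (5.3), and then follow the orbit by (5.2) until time $T-1$. This is allowed because $e^{4\epsilon T}\delta_{s_j}\le c_\chi\rho_{s_j}$.

The resulting offset is at most $e^{3\epsilon T}\delta_{s_j}$, which tends to zero as $T\to\infty$. Since $\epsilon\le\chi/40$ and $\gamma<1/2$, the radius has grown to

$$R(F^{T-1}x)\ge c_1e^{-\epsilon}/\ell_0\ge\rho_{s_0}.$$

For the last step, use the frame $\xi(x')$ of any $x'\in X''$ in place of $\xi(F^Tx)$. By (R) and Lemma 3.3, if $\varsigma$ is small and $T$ is large, then

$$(x,\rho_{s_0},\delta_{s_0})\xrightarrow{\ T\ }(x',\rho_{s_0},\delta_{s_0})\qquad(x\in Z_T,\ x'\in X'').\tag{5.4}$$

The orbits involved stay within $\varepsilon_1/4$ of the orbit of $x$ at all times in $[\gamma T,T)$.

Let $E\subset Z_T$ be a maximal set whose distinct points are at least $\varepsilon_1$ apart at some time in $[\gamma T,T)$. Cover $M$ by $C(L^{\gamma T}/\varepsilon_1)^d$ sets of diameter less than $\varepsilon_1L^{-\gamma T}$. Then (i) gives

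$$\mu(Z_T)\le\#E\cdot C(L^{\gamma T}/\varepsilon_1)^d\,e^{-T(h-\gamma)}.$$

Hence $\frac1T\log\#E\ge h-(2+d\log L)\gamma$ for large $T$.

Fix such a $T$. The finitely many arrows (5.4) with $x,x'\in E$ hold on a common $C^1$ neighborhood of $F$. For $F'$ in this neighborhood, let $\Xi$ be the set of $z$ such that for each $i\in\mathbb Z$ there is $x_i\in E$ with

$$d(F'^{\,iT+k}z,F^kx_i)\le\varepsilon_1/4\qquad(\gamma T\le k<T).$$

The set $\Xi$ is compact and $F'^T$-invariant. The itinerary $(x_i)$ is unique and depends continuously on $z$. By (5.4), every finite itinerary is followed by some orbit segment. By compactness, $F'^T|_\Xi$ therefore factors onto the full shift on $E$.

The variational principle gives an ergodic measure for $F'^T|_\Xi$ with entropy greater than $\log\#E-\gamma$. Averaging its first $T$ images, we obtain an ergodic measure $\nu$ for $F'$ with

$$h_\nu(F')\ge h-(3+d\log L)\gamma.$$

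By (iii) and the choice of $\varepsilon_1$, the integrals of the test functions with respect to $\nu$ and $\mu$ differ by at most $5\gamma$. Since $\gamma$ and the test functions are arbitrary, $\mu$ is persistent. ∎

## 6. Unstable entropy of the perturbed maps

We use the local formula from [HHW], restated in [HWZ, Lemma 4.2]. Let $\mu$ be ergodic. Let $\eta$ be a partition subordinate to unstable manifolds, obtained by cutting a fine finite partition into local unstable leaves. Then, for small $\varepsilon_1>0$ and almost every $x$,

$$-\tfrac1n\log\mu_x^\eta\big(B^u_n(x,\varepsilon_1)\big)\longrightarrow h^u_\mu.\tag{6.1}$$

Here $\mu_x^\eta$ is the conditional measure, and $B^u_n$ is the Bowen ball for the leaf distance.

### 6.1. Words

Let $\mathbb A$ consist of a blank symbol and all pairs $(j,b)$ with $j\ge1$ and $b\in\mathcal N_j$. Define a probability $\pi_0$ on $\mathbb A$ by giving mass $1/2$ to the blank and mass $2^{-j-1}/\#\mathcal N_j$ to $(j,b)$.

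A *model* is a measure $\pi=\frac12(\pi_1+\pi_0^{\otimes l})$ on some $\mathbb A^l$, where $\pi_1$ is a finitely supported probability with rational weights. There are countably many models. For $\bar h>0$ and $n$ divisible by $l$, put

$$\mathcal W_n=\{w\in\mathbb A^n:\pi^{\otimes n/l}(w)\ge e^{-\bar hn}\}.$$

Then $\#\mathcal W_n\le e^{\bar hn}$.

**Lemma 6.1.** *Let $\mu$ be ergodic with $h_\mu(F)<\bar h$. Let $\mathsf a:M\to\mathbb A$ be measurable with $\log\pi_0(\mathsf a)$ integrable, and put $w^n(x)=(\mathsf a(F^kx))_{1\le k\le n}$. There is a model such that, on a set of positive measure, $w^n(x)\in\mathcal W_n$ for all large multiples $n$ of $l$.*

*Proof.* The process $\mathsf a\circ F^k$ has finite entropy, and its entropy rate is at most $h_\mu(F)$. Choose $l$ with $H(w^l)+\log2<\bar hl$. Let $\pi_1$ tend pointwise to the law of $w^l$. By dominated convergence, some model satisfies $-\int\log\pi(w^l)\,d\mu<\bar hl$. Now apply the ergodic theorem to $F^l$. ∎

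### 6.2. Rare words are seldom realized

Fix a model, positive rationals $\bar h,\sigma,\tau,\lambda$ and $\kappa<1$, an integer $Q\ge2$, and a multiple $N$ of $l$ such that

$$N(\sigma+\tau-\bar h)\ge d+2.$$

Put $n=Ns$ and $m=Qn$. Let $\hat a$ and $\hat y$ range over $L^{-3m}$-dense subsets of $I$ and $M$, of cardinality at most exponential in $s$. For $\mathcal B\in\mathfrak B_s$, put $U=\bigcup_{b\in\mathcal B}B(b,3\rho_s)$, and write $\hat F=f_{\hat a}\circ g_\omega$.

For $b\in\mathcal B$ and $w\in\mathcal W_n$, let $T_{b,w}$ be the set of values of $\omega_b$ for which some point $z$ with $d(z,b)\le\rho_s$ satisfies:

- (a) $\hat F^kz\notin U$ for $-m\le k\le n$ with $k\ne0$, and $\hat F^{-k}\hat y\notin U$ for $1\le k\le m$;
- (b) $d(\hat F^{-k}z,\hat F^{-k}\hat y)\le2e^{-\lambda k}$ for $\log n\le k\le m$;
- (c) $d(\hat F^kz,b')\le e^{-j}+L^{-m}$ whenever $1\le k\le n$ and $w_k=(j,b')$.

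These conditions are closed. By (a) and (P1), the set $T_{b,w}$ depends only on the coordinates of $\omega$ outside $\mathcal B$. Call $w$ *rare at $b$* if $|T_{b,w}|\le e^{-\sigma n}$. Let $Z_b$ be the number of rare words $w$ with $\omega_b\in T_{b,w}$.

**Lemma 6.2.** *Almost surely, for every choice of the data above and all large $s$, the following holds. For all $\hat a,\hat y,\mathcal B$, fewer than $s$ points $b\in\mathcal B$ satisfy $Z_b\ge e^{\tau n}$.*

*Proof.* Given the coordinates outside $\mathcal B$, the variables $Z_b$ are independent, and each has mean at most $e^{(\bar h-\sigma)n}$. By Markov's inequality, the probabilities of the events $\{Z_b\ge e^{\tau n}\}$ sum to at most $e^{-s}$. So $s$ of these events occur with probability at most $e^{-s^2}$. There are only exponentially many triples $(\hat a,\hat y,\mathcal B)$, and countably many choices of data. The Borel–Cantelli lemma concludes the proof. ∎

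### 6.3. The entropy formula

*Proof of Theorem D.* Let $\omega$ satisfy Lemma 6.2, and let $F=f_a\circ g_\omega$ be partially hyperbolic. By (2.2), it suffices to exclude an ergodic measure $\mu$ with

$$h^u_\mu>0,\qquad\Lambda_\mu>0,\qquad h_\mu<h^u_\mu+\Lambda_\mu.$$

**Step 1. Choices.** Take rationals $\bar h>h_\mu$, $0<\sigma<\Lambda_\mu$ and $0<\tau<\tau'<h^u_\mu$, with $\bar h<\sigma+\tau$. Let $\lambda'>0$ be the largest center exponent. Take a rational $\lambda$ strictly between $\lambda'$ and all the exponents of $E^u$. Take $Q\ge2$ with $(\lambda-\lambda')Q\ge6\log L$.

Use Lemma 3.1 with $\epsilon$ small compared with $\Lambda_\mu-\sigma$, with $\lambda$, and with the gaps between $0$, $\lambda$ and the exponents. Take $c_1\ll\varepsilon_1$ so that the right side of (3.1) is at most $\epsilon$ on $B(c_1/\ell(x))$. Extend the chart maps from these balls to $\mathbb R^d$. The extensions are $L^2$-Lipschitz.

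Let $Z=\{\ell\le\ell_0\}$ have positive measure, and let $n_Z$ be its first return time. Outside $Z$, let $\mathsf a(x)$ be blank. For $x\in Z$, put $\mathsf a(x)=(j,b')$, where

$$j=j_0+\lceil(1+\log L)\,n_Z(x)\rceil$$

with $j_0$ large, and $b'$ is a nearest point of $\mathcal N_j$. By Kac's formula, Lemma 6.1 applies and provides a model.

Put $\delta=\tau/(2\log L)$, and take a rational $\kappa<\min\{1,\delta/d\}$. Finally, take $N$ to be a large multiple of $l$.

There is a set $X$ of positive measure on which $\ell$ and the first positive visit time to $Z$ are bounded and, uniformly for large $s$ and large $k$:

- $w^n(x)\in\mathcal W_n$;
- $\mu_x^\eta(B^u_k(x,\varepsilon_1))\le e^{-\tau'k}$, by (6.1);
- $d(F^kx,x)\ge e^{-\kappa s/2}$ for $1\le|k|\le m$, by Lemma 3.4.

Fix a typical point $y$ with $\mu_y^\eta(X)>0$. Along $W^u(y)$, backward orbits converge at a rate faster than $\lambda$. So we may replace $X$ by a subset of $X\cap\eta(y)$ of positive conditional measure on which $d(F^{-k}x,F^{-k}y)\le e^{-\lambda k}$ for all $k\ge k_0$.

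Take $\hat a$ and $\hat y$ within $L^{-3m}$ of $a$ and $y$. These replacements move orbits by at most $L^{-m}/4$ during $m$ steps in either direction.

We record a consequence of the coding. Suppose that $x\in X$, that $d(z',x)\le5\rho_s$, and that $d(F^kz',F^kx)\le2e^{-j}+2L^{-m}$ whenever $1\le k\le n$ and $\mathsf a(F^kx)=(j,b')$. Then

$$d(F^kz',F^kx)\le\frac{c_1}{4\,\ell(F^kx)^2}\qquad(0\le k\le n).\tag{6.2}$$

Before the first positive visit to $Z$, this holds because $\rho_s\to0$. At $i$ steps after the latest visit, the distance is at most $2e^{-j_0-i}+2L^{-n}$, while $\ell\le\ell_0e^{\epsilon i}$. So (6.2) holds for large $j_0$ and $s$.

**Step 2. The words of points of $X$ are rare.** Let $x\in X$, $b\in\mathcal B$ with $d(x,b)\le\rho_s$, and $w=w^n(x)$. Let $\omega[t]$ be $\omega$ with $\omega_b$ replaced by $t$, and put $H_t=g_\omega^{-1}\circ g_{\omega[t]}$.

Suppose $t\in T_{b,w}$, with corresponding point $z$. By (a), the backward orbit in (b) is an orbit for the actual $\omega$. Likewise, the forward orbit in (c) is the forward orbit of $H_tz$ for the actual $\omega$. Hence $z'=H_tz$ satisfies (6.2), and

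$$d(F^{-k}z,F^{-k}x)\le4e^{-\lambda k}\qquad(\log n\le k\le m).$$

For $k<\log n$ this distance is at most $2\rho_sL^{\log n}$. So both orbit segments remain where the extended chart maps along the orbit of $x$ agree with the true ones.

We now work in these charts, and keep the names $z$ and $H_t$. Write $G^k$ for the composition of the extended maps from time $0$ to time $k$. Let $V^u$ be the blocks of $E^u$, and let $\Sigma$ be the sum of their exponents.

Push the subspace $V^u$ forward from time $-m$ to time $0$. By Lemma 3.2, we obtain a $\frac12$-Lipschitz graph, parametrized by $v\mapsto\Gamma(v)$ for $v\in V^u$. Let $v_0$ be the $V^u$-component of $z$. By (3.2),

$$|z-\Gamma(v_0)|\le(e^{\lambda'+\epsilon}+2\epsilon)^m\cdot4\ell(F^{-m}x)\,e^{-\lambda m}\le e^{-(\lambda-\lambda')m/2}\le L^{-3n}.$$

By (P1), $H_t$ is the identity outside a small ball and is $C^1$-close to the identity for large $s$. So $H_t\Gamma$ is a 1-Lipschitz graph. Moreover, $|G^kH_t\Gamma(v_0)|\le\frac12$ for $0\le k\le n$.

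Put

$$\mathcal T=\{v\in\mathbb R^d:|G^kv|\le1\text{ for }0\le k\le n\}.$$

Consider those $v\in V^u$ for which $G^nH_t\Gamma(v)$ is within $\frac12$ of $G^nH_t\Gamma(v_0)$. Each step expands the graphs by at least $e^\lambda$. Thus $H_t\Gamma(v)\in\mathcal T$ and $|v-v_0|\le e^{-\lambda n}$. For large $N$, the latter inequality places $\Gamma(v)$ within $2\rho_s$ of $b$.

By Lemma 3.2, the Jacobian of each induced map lies between $(1-\epsilon)^d|\det A_1|$ and $(1+\epsilon)^d|\det A_1|$. So these $v$ form a set of volume at least $C^{-1}e^{-n(\Sigma+2d\epsilon)}$.

Next, slice $\mathcal T$ by affine subspaces parallel to the blocks of all the positive exponents. The same Jacobian estimate gives

$$\mathrm{Leb}(\mathcal T)\le Ce^{-n(\Sigma+\Lambda_\mu-3d\epsilon)}.$$

For each fixed $v$ with $\Gamma(v)$ within $2\rho_s$ of $b$, property (P2) gives

$$|\{t:H_t\Gamma(v)\in\mathcal T\}|\le C\alpha_s^{-d}\,\mathrm{Leb}(\mathcal T).$$

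These $v$ range over a bounded set. Fubini's theorem now yields

$$|T_{b,w}|\le C\alpha_s^{-d}e^{-n(\Lambda_\mu-5d\epsilon)}\le e^{-\sigma n},$$

because $\epsilon$ is small and $\alpha_s^{-d}=e^{d(r+1)n/N}$ with $N$ large. So $w$ is rare at $b$.

**Step 3. Too many rare words are realized.** On local unstable leaves, the leaf distance and the ambient distance are uniformly comparable. A small ball of radius $\varrho$ about $x\in X$ therefore meets $\eta(y)$ inside a leafwise Bowen ball of length at least $\log(1/\varrho)/(2\log L)$. Hence

$$\mu_y^\eta(B(x,\varrho))\le\varrho^\delta$$

for all small $\varrho$, uniformly in $x\in X$.

Discard from $X$ the points within $e^{-\kappa s/2}$ of $\{F^{-k}y:1\le k\le m\}$. Their conditional measure is at most $m(2e^{-\kappa s/2})^\delta$, which tends to zero.

Divide the remaining points into cells according to a nearest point of $\mathcal N_s$. The cells of measure less than $e^{-(d+1)s}$ have total measure tending to zero. Every cell has measure at most $(3\rho_s)^\delta$. So the number of the other cells is at least a fixed positive multiple of $e^{\delta s}$. As $d\kappa<\delta$, at least $s$ of them correspond to points $b$ of a single class $\mathcal B$.

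Let $x$ lie in one of these $s$ cells. Then $U\subset B(x,2e^{-\kappa s})$, and (a)–(c) hold for the actual $\omega_b$, with $z=x$ and $w=w^n(x)$. By Step 2, this word is counted in $Z_b$.

By (6.2) and the comparison of distances, points of one cell with the same word lie in a single ball $B^u_n(x,\varepsilon_1)$. They thus have conditional measure at most $e^{-\tau'n}$. For large $N$ we obtain

$$Z_b\ge e^{\tau'n-(d+1)s}\ge e^{\tau n}$$

for $s$ points $b\in\mathcal B$. This holds for all large $s$, contradicting Lemma 6.2. ∎

## 7. Continuity along generic families

We need three known results on upper semi-continuity. In each, $\nu_j$ is an $F_j$-invariant probability measure and $\nu_j\to\nu$.

- **(U1)** [Yo, Ne, Bu] If $F_j\to F$ in $C^r$ and $L\ge e$ is a Lipschitz constant of $F^{\pm1}$, then $\limsup h_{\nu_j}(F_j)\le h_\nu(F)+\frac{2d}r\log L$.
- **(U2)** [Ya] If $F_j\to F$ in $C^1$ and $F$ is partially hyperbolic, then $\limsup h^u_{\nu_j}(F_j)\le h^u_\nu(F)$.
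- **(U3)** [LVY] If in addition $\dim E^c=1$, then $\limsup h_{\nu_j}(F_j)\le h_\nu(F)$.

Put

$$\hat P(F,\psi)=\max\{P(F,\psi),\max\psi\},\qquad\hat P^u(F,\psi)=\max\{P^u(F,\psi),\max\psi\}.$$

Both are 1-Lipschitz in $\psi$. At $\psi=0$ they equal $h_{\rm top}$ and $h^u_{\rm top}$.

**Lemma 7.1.** *Let $F$ satisfy the conclusion of Theorem C. Then $\hat P(\cdot,\psi)$ is lower semi-continuous at $F$ in the $C^1$ topology. If $F$ is also partially hyperbolic and satisfies the conclusion of Theorem D, then $\hat P^u(\cdot,\psi)$ is lower semi-continuous at $F$ in $\mathrm{Diff}^2(M)$.*

*Proof.* There is nothing to prove if the pressure in question is at most $\max\psi$. Otherwise, ergodic measures that nearly attain it have positive entropy, and hence are persistent. This proves the first assertion.

For the second, such a measure $\mu$ in (2.1) has $h^u_\mu>0$. Theorem D then gives $h^u_\mu=h_\mu-\Lambda_\mu$. The quantity

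$$\Lambda_\mu=\inf_n\frac1n\int\log\max_{0\le j\le\dim E^c}\big\|\wedge^j(DF^n|E^c)\big\|\,d\mu$$

is upper semi-continuous in $(F,\mu)$. So the measures $\nu$ supplied by persistence may be taken to satisfy $\Lambda_\nu<\Lambda_\mu+\gamma$. By (2.2),

$$h^u_\nu(F')\ge h_\nu(F')-\Lambda_\nu>h^u_\mu(F)-2\gamma.$$

Now apply (2.1) to $F'$. ∎

*Proof of Theorem A.* Fix $\psi$ and $\gamma>0$. The set of $f\in\mathrm{Diff}^\infty(M)$ at which the oscillation of $\hat P(\cdot,\psi)$ is less than $\gamma$ is open. As $I$ is compact, the families contained in this set form an open set. We show that they are dense.

Take a smooth family $(f_a)$, and let $L\ge e$ exceed twice the Lipschitz constants of all $f_a^{\pm1}$. Take any large $r$ with $\frac{2d}r\log L<\gamma$. Theorem C provides $g$, arbitrarily $C^r$-close to the identity, such that Lemma 7.1 applies to every $f_a\circ g$.

Together with (U1), this shows that the oscillation of $\hat P(\cdot,\psi)$ in $\mathrm{Diff}^r(M)$ is less than $\gamma$ at every $f_a\circ g$. That condition is $C^r$-open and $I$ is compact. So it still holds after replacing $g$ by a smooth diffeomorphism $g'$ sufficiently $C^r$-close to it. The oscillation in the $C^\infty$ topology is no larger. Since $r$ is arbitrarily large, the families $(f_a\circ g')$ approximate $(f_a)$ in $C^\infty$. This proves density.

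Intersect these open dense sets over $\gamma=1/i$ and over a countable dense set of potentials. For the resulting residual set of families, $\hat P$ is continuous at $(f_a,\psi)$ for every $a$ and every $\psi$. Taking $\psi=0$ proves (1).

For (2), suppose $P(f_a,\varphi)>\beta(f_a,\varphi)$. For some $n$, the potential $\psi=\frac1n\sum_{k<n}\varphi\circ f_a^k$ satisfies

$$\max\psi<P(f_a,\varphi)=P(f_a,\psi).$$

For $(f',\varphi')$ near $(f_a,\varphi)$, the corresponding average $\psi'$ is near $\psi$. Thus $\hat P(f',\psi')$ is near $P(f_a,\varphi)$, and in particular exceeds $\max\psi'$. Hence $P(f',\varphi')=P(f',\psi')=\hat P(f',\psi')$, which proves (2). ∎

*Proof of Theorem B.* Partial hyperbolicity is an open condition. By Theorems C and D, Lemma 7.1 and (U2), a given $C^r$ family can be composed with a diffeomorphism $g$ near the identity so that $\hat P^u(\cdot,\psi)$ is continuous, in the $C^2$ topology, at every member. If $r=\infty$, we first take $g$ of arbitrarily high finite regularity. We then smooth it while keeping the oscillation below $\gamma$, as above.

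So the families along which the oscillation is less than $\gamma$ form an open dense set. The rest of the preceding proof applies unchanged, since $P^u$ is invariant under adding coboundaries [HWZ, §3.3]. This proves (1) and (2). For (3), apply the same argument to $\hat P$, using (U3) in place of (U2). ∎

**Remark 7.2.** The proof of Theorem C uses $\epsilon$ small compared with $1/r$. This is why the $C^\infty$ results are stated for residual sets of families, and we do not claim prevalence in $C^\infty$. Nor do we claim that the invariant sets $\Xi$ of Section 5 are hyperbolic.
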